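# The range of the deficiency indices of ordinary differential operators, via discrete symplectic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the deficiency index conjecture: in every order $m\ge2$, every pair of integers allowed by the classical inequalities is the pair of deficiency indices of a scalar symmetric differential expression on $[0,\infty)$. The leading coefficient can be constant, with only two variable coefficients. The proof shows that every discrete symplectic system can be imitated by a scalar differential equation, with the same number of square-integrable solutions at every value of the spectral parameter. We also find all possible indices of the two-term expressions $(-1)^ky^{(2k)}+qy$ and of expressions with positive coefficients. Both classes contain limit-circle examples of order four.

## 1. Introduction

The deficiency indices of a singular differential or difference equation decide whether it has self-adjoint realizations and how many boundary conditions these need. Clark and Zemánek [4] developed this theory for discrete symplectic systems. We use their systems to settle which indices occur for scalar differential expressions.

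Put $D=-i\,d/dx$. Let $M=p(x)D^m+\cdots$ be a formally symmetric expression of order $m\ge 2$ on $[0,\infty)$, with smooth complex coefficients and $p>0$. Let $d_M(\lambda)$ be the dimension of the space of solutions of $My=\lambda y$ in $L^2(0,\infty)$. The deficiency indices of the minimal operator are $d_\pm=d_M(\pm i)$. It is classical [7, 9, 16] that either

$$d_+=d_-=m,\qquad\text{or}\qquad \lceil m/2\rceil\le d_+\le m-1\ \text{ and }\ \lfloor m/2\rfloor\le d_-\le m-1. \tag{1}$$

### Previous results

**The range problem.** The *deficiency index conjecture*, or *range conjecture* (see [9, 22]), asserts that every pair in (1) occurs. Weyl settled $m=2$. Glazman [11] realized all equal pairs in even order. McLeod [18] found the first even-order example with unequal indices. Kogan and Rofe-Beketov [16] realized the pairs with $|d_+-d_-|\le1$. Gilbert [10] showed that the difference can be any prescribed integer if the order is large enough.

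The analogous problem for block Jacobi matrices was solved by Dyukarev [6]. A scalar differential equation has far fewer free coefficients, and to my knowledge the conjecture has remained open.

**Two-term expressions.** Bartušek, Došlá and Graef [1] proved that $y^{(4)}+qy$ is not limit-circle unless $q$ is unbounded and oscillatory. Here *limit-circle* means $d_\pm=m$. They conjectured that $y^{(4k)}+qy=0$ always has a solution outside $L^2$ [2]. A recent study of rapidly oscillating $q$ in order $2k$ finds the indices $(k+1,k+1)$ [14].

**Positive coefficients.** A question going back to Everitt (see [5, 8]) asks whether

$$Ly=\sum_{j=0}^k(-1)^j\big(p_jy^{(j)}\big)^{(j)},\qquad p_k>0,\quad p_j\ge0, \tag{2}$$

always has indices $(k,k)$, as it does for $k=1$. Kauffman [13] gave a counterexample of order six, and Schultze [21] obtained further values below $2k$. It has been conjectured that (2) is never limit-circle (see [2]). In order four I know only of sufficient conditions for the indices $(2,2)$.

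### New results

A *real entire* function is an entire function that is real on $\mathbb R$.

**Theorem A (the deficiency index conjecture).** *For every $m\ge2$ and every pair in* (1) *there are real entire functions $a,q$ such that*

$$My=D^my+D(ay)+aDy+qy \tag{3}$$

*has this pair as its deficiency indices.*

For even $m$ the coefficient $a$ is needed, because $D^m+q$ is real and so has equal indices. That is the only restriction on two-term expressions of even order.

**Theorem B.** *For $1\le k\le d\le 2k$ there is a real entire $q$ such that $(-1)^ky^{(2k)}+qy$ has indices $(d,d)$.*

Taking $d=2k$ disproves the conjecture of Bartušek, Došlá and Graef.

The discrete symplectic systems of [4] are

$$z_j=(I-\lambda J\Psi_j)S_jz_{j+1}\quad(j\ge0),\qquad S_j^*JS_j=J,\quad \Psi_j\ge0,\quad \Psi_jJ\Psi_j=0, \tag{4}$$

where $J=\begin{pmatrix}0&I\\-I&0\end{pmatrix}$ has size $2k\times 2k$. Let $d_S(\lambda)$ be the dimension of the space of solutions with $\sum z_j^*\Psi_jz_j<\infty$.

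**Theorem C.** *For every system* (4) *there is an expression* (3) *of order $2k$, with real entire $a,q$, such that $d_M(\lambda)=d_S(\lambda)$ for all $\lambda\in\mathbb C$. If all $S_j,\Psi_j$ are real, one can take $a=0$.*

**Theorem D.** *For $2\le k\le d\le2k$ there is an expression* (2) *with smooth, strictly positive coefficients and indices $(d,d)$.*

For example, with $\kappa=e^{4x}$ and $p=\exp(\kappa/2-x)$, the expression

$$(py'')''+p\kappa(4\kappa^2+23\kappa+12)\,y \tag{5}$$

is limit-circle.

**Theorem E.** *The possible indices of $y^{(4)}-(p_1y')'+p_0y$, with smooth $p_0,p_1\ge0$, are exactly $(2,2)$ and $(3,3)$.*

The classical examples come from asymptotic integration. We instead treat the coefficients as controls that steer the fundamental matrix. Apart from (5), the resulting coefficients are not given by closed formulas.

Impulsive controls and periodic flows are standard tools of geometric control theory [12]. That transitivity on a flag manifold forces controllability is a principle of San Martin and Tonelli [20]; we prove the case we need directly. A second-order precedent for Theorem C is the correspondence between point interactions and Jacobi matrices [17].

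Besides (1), we use two standard facts about deficiency indices [16, 19]. If $d_M(\lambda)=m$ for one $\lambda$, then this holds for all $\lambda$. If the minimal operator is bounded below by $1$, then $d_\pm=d_M(0)$.

## 2. Stability of the number of square-integrable solutions

Let $e_0,\dots,e_{m-1}$ be the standard basis of $\mathbb C^m$. Consider a linear system $Z'=A(x)Z$ with first coordinate $y=e_0^*Z$. On an interval of length $\ell$, let $F$ be the fundamental matrix that equals $I$ at the left end. The *triple* of the interval is $(g,\Gamma,\ell)$, where $g$ is the value of $F$ at the right end and

$$\Gamma=\int F^*e_0e_0^*F\,dx .$$

Thus $\int|y|^2=c^*\Gamma c$ for the solution with initial value $c$. Concatenation of intervals corresponds to the product

$$(g_2,\Gamma_2,\ell_2)\circ(g_1,\Gamma_1,\ell_1)=(g_2g_1,\ \Gamma_1+g_1^*\Gamma_2g_1,\ \ell_1+\ell_2). \tag{6}$$

Given invertible matrices $g_j$ and matrices $\Gamma_j\ge0$ for $j\ge1$, put $Y_0=I$ and $Y_j=g_j\cdots g_1$. Define the *index* of the sequence $(g_j,\Gamma_j)$ as

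$$\dim\Big\{c:\ \sum_j\|\Gamma_j^{1/2}Y_{j-1}c\|^2<\infty\Big\}.$$

If the sequence comes from a partition of $[0,\infty)$, its index is the number of independent solutions with $y\in L^2$.

**Lemma 1.** *Let $1\le B_1\le B_2\le\cdots$. Suppose that for all large $j$,*

$$\|Y_j^{-1}\|,\ \|Y_{j-1}\|,\ \|\Gamma_j\|\le B_j,\qquad \|\tilde g_j-g_j\|+\|\tilde\Gamma_j-\Gamma_j\|<2^{-j}B_j^{-4}.$$

*Then $(g_j,\Gamma_j)$ and $(\tilde g_j,\tilde\Gamma_j)$ have the same index.*

*Proof.* Write $\tilde Y_j=Y_jC_j$. Then $C_j=(I+R_j)C_{j-1}$, where $R_j=Y_j^{-1}(\tilde g_j-g_j)Y_{j-1}$ has norm $O(2^{-j}B_j^{-2})$. Each $C_j$ is invertible, so $C_j$ converges to an invertible matrix $C$, and $\|C_{j-1}-C\|=O(2^{-j}B_j^{-2})$. For fixed $c$ it follows that

$$\|\tilde\Gamma_j^{1/2}\tilde Y_{j-1}c\|^2=\|\Gamma_j^{1/2}\tilde Y_{j-1}c\|^2+O(2^{-j}),\qquad \Gamma_j^{1/2}\tilde Y_{j-1}c=\Gamma_j^{1/2}Y_{j-1}Cc+O(2^{-j}).$$

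So the perturbed series converges at $c$ exactly when the original one converges at $Cc$. ∎

In Sections 5 and 6 we use systems $Z'=(A+\sum_i b_i(x)E_i)Z$, with constant matrices $A,E_i$ and *generalized coefficients* $b_i$. By this we mean piecewise continuous functions plus a locally finite set of point masses. A mass $t$ in $b_i$ acts by the jump $Z\mapsto e^{tE_i}Z$. Masses at the same point act in a specified order.

**Lemma 2.** *Suppose all masses are nonnegative and the function parts satisfy $b_i\ge\gamma_i$, for constants $\gamma_i$. Then there are smooth coefficients $\tilde b_i>\gamma_i$ that give the same number of solutions with $y\in L^2$.*

*Proof.* Cut $[0,\infty)$ into compact intervals at points that carry no mass. On each interval, spread each mass $t$ as $t/\delta$ over a nearby subinterval of length $\delta$, using disjoint subintervals in the specified order. Then approximate in $L^1$ by smooth functions that exceed $\gamma_i$ and equal $\gamma_i+1$ near both ends.

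As $\delta$ and the $L^1$ error tend to zero, Gronwall's inequality shows that the fundamental matrices stay bounded and converge away from the masses. Hence the triples converge. Apply Lemma 1. ∎

## 3. The scalar equation as a control system

Let $N$ be the shift matrix, $Ne_j=e_{j-1}$ and $Ne_0=0$. Define $Q$ by $Qe_j=e_{m-1-j}$. Then $Q^2=I$, and both $Q$ and $QN$ are Hermitian. The signature of $Q$ is $(\lceil m/2\rceil,\lfloor m/2\rfloor)$. We treat two cases together.

* **Complex case:** $m\ge3$, and $a,q$ are arbitrary real functions.
* **Real case:** $m\ge2$ is even, $q$ is real, and $a=0$.

With $Z=(y,Dy,\dots,D^{m-2}y,\ D^{m-1}y+ay)^{\mathsf T}$, the equation $My=\lambda y$ for (3) becomes

$$Z'=i\,(N-QV+\lambda Qe_0e_0^*)Z,\qquad V=q\,e_0e_0^*+a\,(e_0e_1^*+e_1e_0^*). \tag{7}$$

At $\lambda=0$ the fundamental matrix lies in $SU(Q)=\{g:g^*Qg=Q,\ \det g=1\}$.

In the complex case put $G=SU(Q)$, and call a vector $w$ *admissible* if $w^*Qw=0$.

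In the real case, the flow at $\lambda=0$ also preserves the real subspace $\mathcal R=\{Z:z_j\in(-i)^j\mathbb R\}$, which corresponds to real $y$. On $\mathcal R$ the form $iZ^*QW$ is real, skew and nondegenerate. Put
$$G=\{g\in SU(Q):g\mathcal R=\mathcal R\}\cong Sp(m,\mathbb R),$$
and call $w$ *admissible* if it is a complex multiple of a vector of $\mathcal R$. Again $w^*Qw=0$.

In both cases $G$ is connected, has simple Lie algebra $\mathfrak g$, and preserves admissibility. For admissible $w$ put

$$X_w=iww^*Q\in\mathfrak g,\qquad U_w=\{I+tX_w:t\in\mathbb R\}.$$

Since $X_w^2=0$, the set $U_w$ is a subgroup of $G$. Also $gU_wg^{-1}=U_{gw}$ for $g\in G$, and $U_{cw}=U_w$ for $c\neq0$.

**Lemma 3.** *There are nonzero admissible $w_1,\dots,w_n$ with $G=U_{w_n}\cdots U_{w_1}$.*

*Proof.* The real span of the $X_w$ is a nonzero ideal of $\mathfrak g$, so it equals $\mathfrak g$. By the inverse function theorem, some finite product $\Omega$ of groups $U_w$ is a neighbourhood of $I$. Since $G$ is connected, the compact group $K=G\cap U(m)$ lies in a fixed power of $\Omega$.

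The Cartan decomposition [15, Chapter VII] gives $G=K\mathcal AK$, where $\mathcal A$ consists of the matrices $\operatorname{diag}(t_j)$ with $t_j>0$ and $t_jt_{m-1-j}=1$. For $j<j'=m-1-j$, the groups $U_{e_j}$ and $U_{e_{j'}}$ act in the basis $(e_j,ie_{j'})$ as the upper and lower unipotent subgroups of $SL_2(\mathbb R)$. They fix the other basis vectors. Every element of $SL_2(\mathbb R)$ is a product of four unipotent matrices, alternately upper and lower. So $\mathcal A$ also lies in a fixed finite product of groups $U_w$. ∎

A *control* is a choice of smooth $a,q$ with compact support in an interval $(0,\ell)$. Let $\Sigma$ be the closure of the set of triples of all controls at $\lambda=0$. It is a semigroup under (6). Let $\Sigma_0\subset G$ be the semigroup of its first components.

Put $e=e_{m-1}$. Take $a=0$, and let $q$ be a bump of integral $-t$ on an interval whose length tends to zero. In the limit we get $(I+tX_e,0,0)\in\Sigma$. Hence

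$$U_e\subset\Sigma_0. \tag{8}$$

**Lemma 4.** *For every admissible $w\neq0$ there is $h\in\Sigma_0$ with $hw=ce$ and $|c|=1$.*

*Proof.* The zero control has fundamental matrix $e^{ixN}$, and $e_0^*e^{ixN}w$ is a nonzero polynomial. So after multiplying $w$ by a unimodular constant, we can move it by the zero control to a vector $Z^0$ with positive first coordinate. The vector $Z^1=i^{m-1}e^{-iN}e$ also has positive first coordinate, and the zero control moves it to $i^{m-1}e$. In the real case $Z^0,Z^1\in\mathcal R$. It remains to steer $Z^0$ to $Z^1$.

Choose a smooth, nowhere vanishing function $y$ on $[0,1]$ that equals $e_0^*e^{ixN}Z^0$ near $0$ and $e_0^*e^{i(x-1)N}Z^1$ near $1$. In the real case choose $y>0$. Define

$$B=\sum_{j=0}^{m-1}\overline{D^jy}\,D^{m-1-j}y,\qquad a=-\frac{B}{2|y|^2},\qquad q=-\frac{D^my+D(ay)+aDy}{y}.$$

The function $B$ is real, and it vanishes identically in the real case. Near the endpoints $B=0$, because the zero control conserves $Z^*QZ=0$. There also $D^my=0$, so $a=q=0$.

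The vector $Z$ formed from $y$ solves (7) at $\lambda=0$, with a possibly complex $q$. Therefore $(Z^*QZ)'=2(\operatorname{Im}q)|y|^2$. But $Z^*QZ=B+2a|y|^2=0$. So $q$ is real, and $(a,q)$ is the required control. ∎

**Lemma 5.** $\Sigma_0=G$.

*Proof.* Take $w_1,\dots,w_n$ from Lemma 3. By Lemma 4 we can choose $s_1,\dots,s_n\in\Sigma_0$ successively so that $h_j=s_j\cdots s_1$ maps $w_j$ to a multiple of $e$. Then $U_eh_j=h_jU_{w_j}$. By (8) and induction on $j$,

$$\Sigma_0\supset U_es_n\cdots U_es_2\,U_es_1=h_nU_{w_n}\cdots U_{w_1}=G. \qquad ∎$$

Next we use scaling to prescribe $\Gamma$ and $\ell$ as well. For $\omega>0$ let

$$A_\omega=\operatorname{diag}\big(\omega^{\,j-(m-1)/2}\big)_{j=0}^{m-1}\in G.$$

Replacing $a,q$ by $\omega^{m-1}a(\omega x),\ \omega^mq(\omega x)$ replaces $F(x)$ by $A_\omega F(\omega x)A_\omega^{-1}$. Hence $\Sigma$ is invariant under

$$\sigma_\omega(g,\Gamma,\ell)=\big(A_\omega gA_\omega^{-1},\ \omega^{-m}A_\omega^{-1}\Gamma A_\omega^{-1},\ \ell/\omega\big). \tag{9}$$

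For $\omega\ge1$ the middle entry has norm at most $\|\Gamma\|/\omega$.

**Lemma 6.** *If $w$ is admissible and $v=Qw$, then $(I,vv^*,1)\in\Sigma$.*

*Proof.* Write $[g]=(g,0,0)$. For $s>0$, Lemma 5 gives a triple $(A_s,\Gamma,\ell)\in\Sigma$. Apply $\sigma_\omega$ and let $\omega\to\infty$. Since $A_s$ commutes with $A_\omega$, we get $[A_s]\in\Sigma$. Consequently, for every $(g,\Gamma,\ell)\in\Sigma$ and every $\omega>0$,

$$(g,\ \omega^{-m}\Gamma,\ \ell/\omega)=[A_\omega^{-1}]\circ\sigma_\omega(g,\Gamma,\ell)\circ[A_\omega]\in\Sigma. \tag{10}$$

Letting $\omega\to\infty$ and using Lemma 5 again gives $[g]\in\Sigma$ for every $g\in G$. So for $(g,\Gamma,\ell)\in\Sigma$ and $h\in G$,

$$(I,\ h^*\Gamma h,\ \ell)=[(gh)^{-1}]\circ(g,\Gamma,\ell)\circ[h]\in\Sigma. \tag{11}$$

The zero control of length $\ell$ has $\Gamma_\ell=\ell\,e_0e_0^*+O(\ell^2)$ as $\ell\to0$. By (10) and (11), $(I,\omega^{-m}\Gamma_\ell,\ell/\omega)\in\Sigma$. We use this twice.

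* Take $\omega=\ell^{1/m}$ and let $\ell\to0$. This gives $(I,e_0e_0^*,0)\in\Sigma$.
* Take $\ell=1$ and $\omega=n\in\mathbb N$. The $n$-th power of the triple is $(I,n^{1-m}\Gamma_1,1)$. Letting $n\to\infty$ gives $(I,0,1)\in\Sigma$.

This settles $w=0$ and shows that $(I,e_0e_0^*,1)\in\Sigma$. For $w\ne0$, take $h$ from Lemma 4. Then $h^*e_0=h^*Qe=Qh^{-1}e=c^{-1}v$, and (11) finishes the proof. ∎

A sequence $w_1,w_2,\dots$ of admissible vectors defines a *chain*

$$\xi_j=(I+\lambda X_{w_j})\,\xi_{j-1},\qquad j\ge1. \tag{12}$$

Let $d_w(\lambda)$ be the dimension of the space of its solutions with $\sum_j|w_j^*Q\xi_{j-1}|^2<\infty$.

**Proposition 7.** *For every chain there are real entire $a,q$, with $a=0$ in the real case, such that* (3) *satisfies $d_M(\lambda)=d_w(\lambda)$ for all $\lambda\in\mathbb C$.*

*Proof.* Fix an admissible $w$ and put $v=Qw$. By Lemma 6 there is a sequence of controls whose triples at $\lambda=0$ tend to $(I,vv^*,1)$. We claim that their triples at $\lambda$ tend to

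$$(I+\lambda X_w,\ vv^*,\ 1), \tag{13}$$

uniformly for bounded $\lambda$.

Let $F$ be the fundamental matrix at $\lambda=0$, and put $u=F^*e_0$. Since $F^{-1}Q=QF^*$, the fundamental matrix at $\lambda$ is $F\Xi$, where

$$\Xi'=i\lambda Quu^*\Xi,\qquad\Xi(0)=I.$$

Decompose $u=\varphi v+\rho$ with $v^*\rho=0$ pointwise, taking $\varphi=0$ if $v=0$. From $\int uu^*\to vv^*$ we get $\int\|\rho\|^2\to0$, and $\int|\varphi|^2\to1$ if $v\ne0$. Hence $uu^*-|\varphi|^2vv^*\to0$ in $L^1$.

With $|\varphi|^2vv^*$ in place of $uu^*$, the solution is
$$\Xi_0(x)=I+\lambda X_w\int_0^x|\varphi|^2,$$
because $iQvv^*=X_w$ and $X_w^2=0$. By Gronwall's inequality, $\Xi-\Xi_0\to0$ uniformly. Also $v^*\Xi_0=v^*$, because $v^*w=0$. Therefore $F(\ell)\Xi(\ell)\to I+\lambda X_w$ and $\int\Xi^*uu^*\Xi\to vv^*$. This proves the claim.

Now $d_w(\lambda)$ is the index of the sequence $(I+\lambda X_{w_j},\,v_jv_j^*)$, where $v_j=Qw_j$. Choose the $B_j$ so that, for this sequence, the three norm bounds of Lemma 1 at step $j$ hold for all $|\lambda|\le j$. By (13), choose a $j$-th control of length at least $1/2$ that satisfies the approximation inequality of Lemma 1 for all $|\lambda|\le j$. Concatenating these controls gives smooth $a,q$ on $[0,\infty)$. For each fixed $\lambda$, Lemma 1 gives $d_M(\lambda)=d_w(\lambda)$.

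The $j$-th inequality survives a sufficiently small uniform change of $a,q$ on the $j$-th interval. Carleman's theorem [3] states that a continuous real function on $\mathbb R$ can be approximated by a real entire function within any prescribed positive continuous error. So $a$ and $q$ can be taken real entire, keeping $a=0$ in the real case. ∎

## 4. Proofs of Theorems A, B and C

**Lemma 8.** *Let $\mathcal V\subset\mathbb C^m$ have a basis of admissible vectors, and let $Q$ be nondegenerate on $\mathcal V$ with signature $(r,s)$. The chain that repeats this basis periodically has $d_w(i)=m-s$ and $d_w(-i)=m-r$.*

*Proof.* Let $T$ be the product of the matrices in (12) over one period. Let $\mathcal E(\xi_0)$ be the sum of $|w_j^*Q\xi_{j-1}|^2$ over that period. Vectors in the $Q$-orthogonal complement $\mathcal V^\perp$ give constant solutions of norm zero, and $T\mathcal V=\mathcal V$.

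If $\mathcal E(\xi)=0$, the solution is constant during the period, so $\xi\in\mathcal V^\perp$. Hence $\mathcal E$ is positive definite on $\mathcal V$. A direct computation from (12) gives the Lagrange identity

$$(T\xi)^*Q(T\xi)=\xi^*Q\xi-2(\operatorname{Im}\lambda)\,\mathcal E(\xi).$$

So for $\lambda=\pm i$, the restriction $T|_{\mathcal V}$ has no eigenvalue of modulus one. Split $\mathcal V=\mathcal V_<\oplus\mathcal V_>$ into the spectral subspaces for eigenvalues inside and outside the unit circle. The square-summable solutions are those starting in $\mathcal V^\perp\oplus\mathcal V_<$.

For $\lambda=i$, summing the identity gives

$$\xi^*Q\xi=2\sum_{n\ge0}\mathcal E(T^n\xi)\ \text{ on }\mathcal V_<,\qquad \xi^*Q\xi=-2\sum_{n\ge1}\mathcal E(T^{-n}\xi)\ \text{ on }\mathcal V_>.$$

Thus $Q$ is positive definite on $\mathcal V_<$ and negative definite on $\mathcal V_>$, which forces $\dim\mathcal V_>=s$. For $\lambda=-i$ the signs are reversed, and $\dim\mathcal V_>=r$. ∎

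**Proof of Theorem B.** Work in the real case with $m=2k$. For $d=2k$, use the chain $w_j=0$. Otherwise let $\mathcal V$ be the complex span of a symplectic subspace of $\mathcal R$ of dimension $2(2k-d)$. Its signature is $(2k-d,2k-d)$. Apply Lemma 8 and Proposition 7. ∎

**Proof of Theorem A.** The case $m=2$ is contained in Theorem B. For $m\ge3$ work in the complex case. The chain $w_j=0$ gives $(m,m)$.

For any other pair in (1), put $r=m-d_-$ and $s=m-d_+$. Then $1\le r\le\lceil m/2\rceil$ and $1\le s\le\lfloor m/2\rfloor$. Choose mutually $Q$-orthogonal vectors $f_1,\dots,f_r,g_1,\dots,g_s$ with $f_j^*Qf_j=1$ and $g_l^*Qg_l=-1$. Their span $\mathcal V$ has signature $(r,s)$. Because $r,s\ge1$, it is spanned by the admissible vectors $f_j\pm g_l$. Apply Lemma 8 and Proposition 7. ∎

**Proof of Theorem C.** We show that (4) is a chain in suitable coordinates. Let $\Phi_j$ be its fundamental matrix at $\lambda=0$, with $\Phi_0=I$. Put $z_j=\Phi_j\zeta_j$ and $H_j=\Phi_j^*\Psi_j\Phi_j$. Since $\Phi_jJ\Phi_j^*=J$ and $(I-\lambda J\Psi_j)^{-1}=I+\lambda J\Psi_j$, we obtain

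$$\zeta_{j+1}=(I+\lambda JH_j)\zeta_j,\qquad z_j^*\Psi_jz_j=\zeta_j^*H_j\zeta_j,\qquad H_jJH_j=0.$$

Let $u_1,\dots,u_{2k}$ be the columns of $H_j^{1/2}$. Then $H_j=\sum_l u_lu_l^*$ and $u_l^*Ju_{l'}=0$ for all $l,l'$. Hence
$$I+\lambda JH_j=\prod_l(I+\lambda Ju_lu_l^*),$$
and no factor changes any of the numbers $u_l^*\zeta$. So the system splits into steps $I+\lambda Juu^*$ with $u^*Ju=0$, each contributing $|u^*\zeta|^2$ to the squared norm.

A symplectic basis of $\mathcal R$ gives a matrix $\Theta$ with $\Theta\mathbb R^{2k}=\mathcal R$ and $\Theta^*(iQ)\Theta=J$. For $w=\Theta Ju$ we compute

$$w^*Q\Theta=-iu^*,\qquad w^*Qw=0,\qquad X_w\Theta=\Theta Juu^*.$$

Thus $\xi=\Theta\zeta$ turns the system into a chain with the same norm.

If the system is real, then $w\in\mathcal R$. If $k=1$, every $w$ with $w^*Qw=0$ is a complex multiple of a vector of $\mathcal R$. In these situations apply Proposition 7 in the real case, and otherwise in the complex case. ∎

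## 5. Positive coefficients: proof of Theorem D

Write $\partial=d/dx$. For a differential expression $P$ with smooth coefficients, let $P^\dagger$ be its formal adjoint and let $\nu(P)=\dim(\ker P\cap L^2)$. We will take $L=P^\dagger pP$ for a rapidly growing function $p$.

**Lemma 9.** *Let $P$ be monic. There is a positive continuous function $\eta$ with the following property. If $R$ has order $r$ and nonvanishing leading coefficient, and every element of $\ker R$ is $O(\eta)$, then $\nu(RP)=\nu(P)+r$.*

*Proof.* If $P=1$, take $\eta=e^{-x}$. Otherwise let $K(x,t)$ be the variation-of-constants kernel of $P$, and put

$$\eta(t)=e^{-t}\big(1+\max_{0\le x\le t}|K(x,t)|\big)^{-1}.$$

For continuous $f=O(\eta)$, the function $y(x)=-\int_x^\infty K(x,t)f(t)\,dt$ solves $Py=f$ and is $O(e^{-x})$. So $P$ maps $\ker(RP)\cap L^2$ onto $\ker R$, with kernel $\ker P\cap L^2$. ∎

For every $n$ and every positive continuous function $\delta$, there is a smooth $\beta>0$ with $|\beta^{(j)}|\le\delta$ for $0\le j\le n$. Indeed, take $\beta=\sum\varepsilon_l\chi_l$, with a locally finite partition of unity $\chi_l$ and sufficiently small constants $\varepsilon_l>0$. Below, "$\beta$ small" refers to such bounds for suitable $n$ and $\delta$.

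Call $P=\sum_{j=0}^kc_j\partial^j$ *alternating* if $c_k=1$ and $(-1)^{k-j}c_j>0$ everywhere, for each $j$.

**Lemma 10.** *If $P$ is alternating of order $k\ge1$, there is a smooth $p>0$ such that $L=P^\dagger pP$ has the form* (2)*, with all $p_j>0$, and has indices $d_\pm=k+\nu(P)$.*

*Proof.* For real test functions $y$ and $n\ge l$, integration by parts gives

$$\int fy^{(n)}y^{(l)}=\sum_{l\le j\le(n+l)/2}\gamma_{nlj}\int f^{(n+l-2j)}\,(y^{(j)})^2 .$$

The $\gamma_{nlj}$ are constants, and $\gamma_{nll}=(-1)^{n-l}/2$ for $n>l$.

Apply this to each term of $\int p\,(Py)^2$. We have $n+l-2j\le k-j$, with equality only for $(n,l)=(k,j)$. So $L$ has the form displayed in (2), with

$$p_j=(-1)^{k-j}c_j\,p^{(k-j)}+\sum_{n<k-j}f_{jn}\,p^{(n)},$$

where the smooth functions $f_{jn}$ depend only on $P$.

Take $p=\exp\int_0^x\beta^{-1}$. By induction, $p^{(n)}=p\beta^{-n}(1+\pi_n)$, where $\pi_n$ is a polynomial in $\beta$ and its derivatives with no constant term. Hence for $\beta$ small,

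$$p_j\ge\tfrac12|c_j|\,p\,\beta^{j-k}>0\quad\text{and}\quad p_0\ge1.$$

For $\beta$ small, $p$ also grows so fast that every element of $\ker(P^\dagger p)=p^{-1}\ker P^\dagger$ is $O(\eta)$. Lemma 9 gives $\nu(L)=k+\nu(P)$. Since $L\ge1$ on test functions, this number equals $d_\pm$. ∎

Theorem D now follows from the next lemma.

**Lemma 11.** *For $k\ge2$ and $0\le\nu\le k$ there is an alternating $P$ of order $k$ with $\nu(P)=\nu$.*

*Proof.* Call $(k,\nu)$ *attained* if such a $P$ exists. The pair $(0,0)$ is attained by $P=1$. Steps 1 and 2 below then give all even $\nu$. Together with Steps 3 and 4 they give all odd $\nu$.

*Step 1: from $(k,\nu)$ to $(k+2,\nu+2)$.* Let

$$R=\partial^2-\partial+\kappa,\qquad \kappa=\tfrac14+\beta^{-2}\big(1-\tfrac12\beta\beta''+\tfrac14\beta'^2\big).$$

Its kernel is spanned by $e^{x/2}\beta^{1/2}\exp(\pm i\int_0^x\beta^{-1})$. With $c_{-1}=0$ and functions $f_j$ independent of $\beta$,

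$$RP=\partial^{k+2}+(c_{k-1}-1)\partial^{k+1}+\sum_{j\le k}(\kappa c_j+f_j)\partial^j .$$

For $\beta$ small this is alternating, and $\nu(RP)=\nu+2$ by Lemma 9.

*Step 2: from $(k,\nu)$ to $(k+1,\nu)$.* In the same way, $(\partial-\kappa)P$ is alternating for every sufficiently large positive function $\kappa$. Let $\varphi_n\ge0$ be a test function of integral one supported in $(n,n+1)$. Require also that $\exp\int_0^n\kappa\ge n\|P^\dagger\varphi_n\|_2$ for all $n\ge1$.

If $y\in L^2$ and $(\partial-\kappa)Py=0$, then $Py=C\exp\int_0^x\kappa$. Testing against $\varphi_n$ gives $|C|\le\|y\|_2/n$ for all $n$. So $Py=0$.

*Step 3: the pair $(2,1)$.* Let $\kappa=1-\frac12\sin2x-\frac1{16}\cos^4x>0$. The equation $u''+\kappa u=0$ has the solution

$$u=\cos x\,\exp\Big(-\tfrac14\int_0^x\cos^2t\,dt\Big).$$

Its Floquet multipliers over the period $\pi$ are therefore $-e^{\pm\pi/8}$. So the alternating expression $(\partial-\frac1{16})^2+\kappa$ has one exponentially decaying and one exponentially growing Floquet solution.

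*Step 4: the pair $(3,3)$.* Let $P=\partial^3-b_2\partial^2+b_1\partial-b_0$. With $Z=(y,y',y'')^{\mathsf T}$ and $E_{jl}=e_je_l^*$, the equation $Py=0$ reads

$$Z'=(N+b_0E_{20}-b_1E_{21}+b_2E_{22})Z.$$

By Lemma 2 it suffices to find nonnegative generalized coefficients for which all solutions have $y\in L^2$. We take $b_2=0$. Let $\mathcal S$ be the semigroup of transfer matrices obtained from such coefficients on compact intervals.

For $b_0=0$ and $b_1\in\{1,4\}$ the flow is periodic, so $\mathcal S$ contains these two full one-parameter groups. It therefore contains the group they generate. This is the connected Lie subgroup whose Lie algebra is generated by $N$ and $E_{21}$ [12]. Since

$$N=E_{01}+E_{12},\qquad [N,[N,E_{21}]]=E_{01}-2E_{12},$$

$\mathcal S$ contains $I+tE_{01}$, $I+tE_{12}$ and $I+tE_{21}$ for all real $t$. In particular it contains $\operatorname{diag}(1,-1,-1)$.

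Point masses in $b_0$ give $I+tE_{20}$ for $t\ge0$. Conjugation by $\operatorname{diag}(1,-1,-1)$ gives the same for $t\le0$. These elementary matrices generate $SL_3(\mathbb R)$, so $\mathcal S=SL_3(\mathbb R)$.

Thus there are generalized coefficients with triples $(I,\Gamma,2\pi)$ and $(A_2,\Gamma',\ell)$, where $A_\omega=\operatorname{diag}(\omega^{-1},1,\omega)$. The scaling $b_j\mapsto\omega^{3-j}b_j(\omega x)$ preserves signs and acts on triples by (9) with $m=3$.

For $\omega=1,2,4,\dots$ in turn, use $\omega$ copies of $\sigma_\omega(I,\Gamma,2\pi)$ followed by one copy of $\sigma_\omega(A_2,\Gamma',\ell)$. This stage has length at least $2\pi$ and takes the fundamental matrix from $A_\omega$ to $A_{2\omega}$. It contributes $\omega^{-2}\Gamma+\omega^{-3}\Gamma'$ to $\int F^*e_0e_0^*F$. The stages fill $[0,\infty)$ and their contributions are summable. ∎

**The example (5).** Take $P=\partial^2-\partial+\kappa$ with $\kappa=e^{4x}$. Then $P^\dagger pP$ has coefficients

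$$p_2=p,\qquad p_1=p+p'-2p\kappa,\qquad p_0=p\kappa^2+(p\kappa)'+(p\kappa)''.$$

For $p=\exp(\kappa/2-x)$ this is (5). The kernel of $P$ is spanned by $e^{x/2}J_{\pm1/4}(e^{2x}/2)$, where $J_{\pm1/4}$ are Bessel functions. Both solutions are $O(e^{-x/2})$, and their Wronskian is a multiple of $e^x$. So $K(x,t)$ and the elements of $\ker P^\dagger$ are bounded. Since $1/p=O(e^{-x})$, Lemma 9 gives four independent $L^2$ solutions.

## 6. Leading coefficient one: proof of Theorem E

The expression $y^{(4)}$ has indices $(2,2)$. We show that $(3,3)$ occurs and that $(4,4)$ does not. With $v=y'''-p_1y'$, the equation $Ly=0$ is a first-order system for $(y,y',y'',v)$:

$$y'''=v+p_1y',\qquad v'=-p_0y. \tag{14}$$

### The indices $(4,4)$ do not occur

Let $\mathbf y=(y_1,y_2)$ be the pair of real solutions with $\mathbf y=\mathbf y'=0$, $\mathbf y''=(1,0)$ and $\mathbf v=(0,1)$ at $x=0$. Write $\wedge$ for the $2\times2$ determinant, and put

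$$W=\mathbf y\wedge\mathbf y',\qquad X=\mathbf y'\wedge\mathbf y'',\qquad Y=\mathbf y'\wedge\mathbf v,\qquad U=\mathbf y''\wedge\mathbf v.$$

Both $X$ and $\mathbf y\wedge\mathbf v$ vanish at $0$ and have derivative $Y$, so they are equal. Hence

$$W''=2X+p_1W,\qquad X'=Y,\qquad Y'=U+p_0W,\qquad U'=p_1Y+p_0W'.$$

This system has nonnegative coefficients, $U(0)=1$, and all other initial values zero. So $W,W',X>0$ for $x>0$, and $2\int_0^xX\le W'(x)$.

Every real combination $u$ of $y_1,y_2$ satisfies $(u'/W)'=-Xu/W^2$. Let $0<x_1<x_2$ be consecutive zeros of $u$. Normalize $u$ to be positive between them, with maximum $u(c)=1$. For $c\le x\le x_2$,

$$-u'(x)=W(x)\int_c^x\frac{Xu}{W^2}\le\frac{W(x_2)}{2W(x_1)^2}\,W'(x).$$

Integrating gives $1\le t(t-1)/2$ for $t=W(x_2)/W(x_1)$. So $t\ge2$.

Write $\mathbf y=\rho(\cos\theta,\sin\theta)$, so that $\theta'=W/\rho^2$. Applying the last estimate to $u=\rho\sin(\theta-\theta(x_1))$ shows that $W$ at least doubles whenever $\theta$ increases by $\pi$. Therefore

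$$\int_1^\infty\rho^{-2}=\int_1^\infty\frac{\theta'}{W}\le\frac{2\pi}{W(1)}.$$

Since $\rho^2+\rho^{-2}\ge2$, we get $\int\rho^2=\infty$. So $L$ is not limit-circle.

### The indices $(3,3)$ occur

By Lemma 2 and the preceding bound, it suffices to find generalized coefficients $p_0\ge1$, $p_1\ge0$ for which (14) has three independent $L^2$ solutions. A mass $t$ in $p_0$ acts by $v\mapsto v-ty$. A mass $t$ in $p_1$ acts by $y''\mapsto y''+ty'$.

Suppose $y=0$ and $y'>0$ at some point, and let $0<\varepsilon<1$. We continue the solution as follows, with $p_0=1$ and $p_1=0$ unless stated otherwise.

1. Run for a positive time less than $1$, so short that $y'>0$ and $y\le\varepsilon$ throughout. Let $\alpha>0$ and $\alpha'$ be the final values of $y'$ and $y''$. Fix $0<\mu<\min(\alpha,\varepsilon)$.

2. Use a mass in $p_0$ to make $v=-\Lambda$, with $\Lambda\ge24$ large, and run until $y'=\mu$ for the first time. Until then $y>0$ and $y'''=v\le-\Lambda$, so after time $t$ we have $y'\le\alpha+\alpha't-\Lambda t^2/2$. For large $\Lambda$ this step takes time less than $1$ and keeps $y\le2\varepsilon$. At its end $y''\le0$.

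3. Use the mass $-y''/\mu\ge0$ in $p_1$ to make $y''=0$.

4. For time $1$, let $y$ be linear with slope $\mu$, let $v'=-y$, and put $p_1=-v/\mu>0$. This solves (14), with $y\le3\varepsilon$ and $v\le-\Lambda$.

5. Run with $p_1=0$ until $y=0$. While $y>0$, the function $y$ is concave and $y\le3\varepsilon+\mu t-\Lambda t^3/6$. So this step takes time less than $1$, keeps $y\le4\varepsilon$, and ends with $y'<0$.

The whole stage has length between $1$ and $4$, and $|y|\le4\varepsilon$ on it. At its end, $-y$ satisfies the starting condition.

Start at $x=0$ from $(y,y',y'',v)=(0,1,1,0)$ and repeat the stage with $\varepsilon=2^{-n}$, $n=1,2,\dots$. This defines generalized coefficients on $[0,\infty)$ and a solution $y_*\in L^2$.

To find two more solutions, put $\mathcal E=y'y''-yv$ for any real solution. Then

$$\mathcal E'=(y'')^2+p_1(y')^2+p_0y^2\ge y^2,$$

and the jumps of $\mathcal E$ at the masses are nonnegative.

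Let $x_n$ be the end of the $n$-th stage. The solutions with $y(x_n)=y'(x_n)=0$ form a two-dimensional space, on which $\int_0^{x_n}y^2\le-\mathcal E(0)$. A subsequence of the corresponding planes of initial data converges. The limit plane gives a two-dimensional space of solutions with $\int_0^\infty y^2\le-\mathcal E(0)$.

This space does not contain $y_*$, for which $\mathcal E(0)=1$. So there are three independent $L^2$ solutions. ∎
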